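# Homotopy invariance of configuration spaces away from the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:N\to M$ be a homotopy equivalence of closed simply connected smooth or PL manifolds. We prove that, for every number of points, the configuration spaces of $N$ and $M$ are homotopy equivalent after inverting 2, compatibly with permuting and forgetting points. If the Kervaire classes of $f$ vanish, no localization is needed.

## 1. Introduction

For a finite set $S$, let $F_S(M)$ be the space of injections $S\to M$. These spaces form a diagram $F_\bullet(M)$, contravariant in injections of finite sets. Write $F_{\le k}(M)$ for its restriction to sets with at most $k$ elements. Equivalences of diagrams are homotopy coherent. In particular, an equivalence $F_{\le k}(N)\simeq F_{\le k}(M)$ gives homotopy equivalences of both the ordered and the unordered configuration spaces.

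Ayala, Francis and Tanaka [AFT, §1] assemble these spaces into the enter-path category of the Ran space. They ask how much of the topology of $M$, and of its $L$-theory, this category remembers. For the spaces $F_S(M)$ themselves, the expected answer is a long-standing conjecture.

**Conjecture.** Homotopy equivalent closed simply connected manifolds have homotopy equivalent configuration spaces.

### Previous results

Simple connectivity is necessary, by Longoni–Salvatore [LS]. The main positive results are as follows; see the introduction of [I2] for a fuller account.

* The case of two points is due to Levitt [Le] for 2-connected manifolds and to Schultz for simply connected smooth manifolds.
* The loop spaces [Le] and the stable homotopy types [AK, Kn, Ma] are invariant.
* The real homotopy types are invariant, by Idrissi [I1] and Campos–Willwacher [CW].
* Cirici–Horel [CH] determine the $p$-complete homotopy types for varieties of Tate type, when $p$ is large relative to the number of points.
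* Idrissi [I2] proves the conjecture for at most $c$ points in $c$-connected smooth $d$-manifolds, $c\ge2$. For any number of points he proves invariance of the Postnikov truncation in degree $(\max(2,c)+1)(d-2)$.

### Results

Let $\mathbf L(R)$ be the periodic quadratic $L$-theory spectrum of a ring $R$. A homotopy equivalence $f:N\to M$ of closed oriented $d$-manifolds has a normal invariant $t(f)\in H_d(M;\mathbf L(\mathbb Z))$ [R3, §18]. Let
$$\kappa(f)\in H_d(M;\mathbf L(\mathbb F_2))$$
be its image. This records the classical Kervaire classes of $f$, which lie in the groups $H^{4j+2}(M;\mathbb F_2)$ (see Lemma 2.1).

**Theorem A.** Let $f:N\to M$ be a homotopy equivalence of closed simply connected smooth or PL manifolds.

1. For every $k$, there is an equivalence $F_{\le k}(N)[\tfrac12]\simeq F_{\le k}(M)[\tfrac12]$.
2. If $\kappa(f)=0$, then $F_{\le k}(N)\simeq F_{\le k}(M)$ for every $k$.
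3. The entire diagrams $F_\bullet(N)^\wedge_p$ and $F_\bullet(M)^\wedge_p$ are equivalent for every odd prime $p$, and for $p=2$ if $\kappa(f)=0$.

**Corollary B.** Let $M$ be as above, of dimension $d$, and put $b=\sum_{0<4j+2<d}\dim H^{4j+2}(M;\mathbb F_2)$.

1. If $b=0$, the conjecture holds for all closed PL manifolds homotopy equivalent to $M$.
2. In general these manifolds fall into at most $2^b$ classes, such that two manifolds in one class have equivalent $F_{\le k}$ for all $k$.
3. There are infinitely many closed simply connected smooth 9-manifolds, distinguished by their first Pontryagin classes, with equivalent $F_{\le k}$ for all $k$.

I do not prove the full conjecture. The 2-primary case with $\kappa(f)\ne0$ remains open. I also do not claim that the equivalences lie over the powers of $f$, or that they extend to enter-path categories.

The geometric input is an approximation theorem. A *controlled $\mathbb F_p$-equivalence* is a sequence of maps to $M$ whose mod $p$ mapping cones have chain contractions that move points by distances tending to zero. A precise definition is in §2.

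**Theorem C.** Let $f$ be as in Theorem A, with $d\ge5$. Let $p$ be a prime, and assume $\kappa(f)=0$ if $p=2$. There are simply connected PL $\mathbb F_p$-homology spheres $\Sigma_i$ and a controlled $\mathbb F_p$-equivalence
$$g_i:N\#\Sigma_i\to M .$$
If $c_i:N\#\Sigma_i\to N$ is the collapse map, then $g_i^*=c_i^*f^*$ on $H^*(-;\mathbb Z/p^r)$ for all $r$. For even $d$ one can take $\Sigma_i=S^d$ and $g_i\simeq f$.

By contrast, a sufficiently controlled *homotopy* equivalence is homotopic to a homeomorphism [CF]. The difference is that the form $E_8$ becomes hyperbolic over the $p$-adic integers $\mathbb Z_p$.

We prove Theorem C in §§2–4, deduce Theorem A(3) in §5, and assemble the primes in §6.

The idea of weakening control was suggested by Dranishnikov–Ferry–Weinberger [DFW] and by the use of residual finiteness for Milnor spheres in Krannich–Kupers [KK]. Section 3 is a quadratic variant of Higman's linearization trick. The odd-dimensional surgery follows the pattern of Cappell–Shaneson homology surgery [CS]. Section 6 adapts arithmetic arguments of Sullivan [Su] and Wilkerson [Wi].

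In dimensions at most 4, the manifolds in Theorem A are homeomorphic, by the classification of surfaces and the theorems of Perelman and Freedman. From now on $d\ge5$, $n=\lfloor d/2\rfloor$, and manifolds are PL and oriented. Until §6 we fix $p$ as in Theorem C.

## 2. Preliminaries on surgery

**Lemma 2.1.** The image of $t(f)$ in $H_d(M;\mathbf L(\mathbb Z_p))$ is zero. Moreover, for fixed $M$, the invariant $\kappa$ takes at most $2^b$ values on homotopy equivalences with target $M$.

*Proof.* Reduction $\mathbf L(\mathbb Z_p)\to\mathbf L(\mathbb F_p)$ is an equivalence [W2]. This settles the first claim for $p=2$.

In degrees $0,1,2,3$ mod 4, the groups $L_*(\mathbb Z)$ are $\mathbb Z,0,\mathbb Z/2,0$, the first generated by $E_8$. For odd $p$, the group $L_*(\mathbb F_p)$ has order 4 in degrees divisible by 4 and is zero otherwise.

The map $\mathbf L(\mathbb Z)\to\mathbf L(\mathbb F_p)$ is a map of $MSO$-module spectra, and the unit of $MSO_{(2)}$ factors through $H\mathbb Z_{(2)}$ [TW]. Generators of $L_*(\mathbb Z)$ therefore give an equivalence
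$$H\mathbb Z_{(2)}\wedge\bigvee_j\bigl(S^{4j}\vee(S^{4j+2}\cup_2e^{4j+3})\bigr)\longrightarrow\mathbf L(\mathbb Z)_{(2)}.$$
The form $E_8$ is hyperbolic over every $\mathbb F_p$, so the spheres map trivially to $\mathbf L(\mathbb F_p)$. For odd $p$ so do the Moore spectra, for degree reasons. The module structure now shows that $\mathbf L(\mathbb Z)\to\mathbf L(\mathbb F_p)$ is null for odd $p$.

For $p=2$, the same argument shows that $\kappa(f)$ depends only on the components of $t(f)$ in $H_{d-4j-2}(M;\mathbb F_2)\cong H^{4j+2}(M;\mathbb F_2)$. The component with $4j+2=d$ is the surgery obstruction of $f$, which is zero. ∎

### Control

Fix a PL path metric on $M$. We work with sequences indexed by a *level* $i\ge1$, usually suppressed from the notation.

Define an additive category $\mathcal A(R)$ as follows. An object is a sequence of finitely generated based free $R$-modules, each basis element having a position in $M$. The *propagation* of a matrix is the largest distance between basis elements joined by a nonzero entry. The morphisms, called *controlled* maps, are sequences of matrices whose propagation tends to zero. Transposition is an involution on $\mathcal A(R)$.

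Given a sequence $g:X\to M$ of maps of compact polyhedra, a family of cells in $X$, or of maps into $X$, is *small* if the largest diameter of their images in $M$ tends to zero. Using small cells, the desuspended mapping cone of $g$ is a chain complex $C(g)$ in $\mathcal A(\mathbb Z)$, well defined up to chain equivalence. We call it the *kernel complex*. The sequence $g$ is a **controlled $\mathbb F_p$-equivalence** if $C(g)\otimes\mathbb F_p$ is contractible in $\mathcal A(\mathbb F_p)$.

We need three standard facts. For an overview see [PQR, §§4–5].

**(S1) Quadratic kernels.** *Let $g$ be a sequence of degree one normal maps, each normally bordant to $f$. Then $C(g)$ has a $d$-dimensional quadratic Poincaré structure $\psi$ in $\mathcal A(\mathbb Z)$, which at each level is the usual surgery kernel. A sequence of normal bordisms starting at $g$ gives an algebraic cobordism starting at $(C(g),\psi)$. The complex $(C(g),\psi)$ is null-cobordant in $\mathcal A(\mathbb Z_p)$.*

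To obtain this, choose triangulations $\mathcal T_i$ of $M$ with mesh tending to zero. Make the maps transverse to the dual cells by small homotopies. The kernels over the dual cells form a quadratic Poincaré complex of $(\mathbb Z,\mathcal T_i)$-modules, and bordisms give cobordisms [R3, §9]. This complex represents $t(f)$ under the isomorphism
$$L_d(\mathbb A(R,\mathcal T_i))\cong H_d(M;\mathbf L(R)),$$
which is natural in $R$ [R3, §§14, 18]. By Lemma 2.1 it is null-cobordant over $(\mathbb Z_p,\mathcal T_i)$. Algebraic surgery confines the null-cobordisms to a range of degrees depending only on $d$.

Morphisms of $(R,\mathcal T_i)$-modules join only incident simplices. The chain dual of a module located at a simplex is its ordinary dual tensored with the cochains of that simplex, so the two duals are equivalent with control. Assembly therefore gives the asserted complexes and cobordisms in $\mathcal A(R)$.

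**(S2) Surgery below the middle dimension** ([W1, Theorems 1.1, 1.2]; with control, [Q], [FP, §5]). *There is a sequence $g:N_1\to M$, normally bordant to $f$, such that $M$ is obtained from $N_1$, up to controlled homotopy equivalence, by attaching small cells of dimension greater than $n$.*

This is Wall's construction, applied to a fine cell structure on the mapping cylinder of $f$. It has the following consequences.

* Points of $N_1$ with nearby images are joined by small arcs, and small loops bound small discs.
* Write $P[n]$ for the module $P$ placed in degree $n$. Any controlled chain map $P[n]\to C(g)$ is represented by small framed immersed $n$-spheres with small null-homotopies in $M$. To see this, tube together attaching spheres of the relative $(n+1)$-cells.
* By duality, $C(g)$ is equivalent to a complex in degrees $n,\dots,d-n$ whose top term is a stably free direct summand of an object of $\mathcal A(\mathbb Z)$.

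We may take this top term to be an object of $\mathcal A(\mathbb Z)$. For odd $d$, add an elementary contractible complex. For even $d$, take connected sums with small copies of $S^n\times S^n$. Such sums add any desired hyperbolic form $H(P)$, on $P\oplus P^*$, to the kernel.

**(S3) Highly connected null-cobordisms** ([R1, I, §§4–5], [R2]). *Let $(C,\psi)$ be a null-cobordant $d$-dimensional quadratic Poincaré complex in an additive category with involution.*

* *If $d=2n$ and $C$ lies in degree $n$, the associated form is stably hyperbolic.*
* *If $d=2n+1$ and $C$ lies in degrees $n,n+1$, some algebraic surgery with data $C\to P^*[n+1]$ has contractible effect.*

## 3. Making a Lagrangian controlled

Let $\epsilon=\pm1$. An $\epsilon$-quadratic form is a matrix $\psi$ modulo matrices $\chi-\epsilon\chi^*$. A *Lagrangian* of a nonsingular form is a direct summand of half rank on which the form is zero.

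**Proposition 3.1.** Let $(K,\psi)$ be a nonsingular $\epsilon$-quadratic form in $\mathcal A(\mathbb Z)$. Suppose it is hyperbolic over $\mathbb Z$ at each level, and hyperbolic in $\mathcal A(\mathbb Z_p)$. Then there are objects $L,P$ and a controlled map $j:L\to K\oplus H(P)$ over $\mathbb Z$ such that:

1. at each level, $j$ is the inclusion of a Lagrangian;
2. $j$ has a controlled left inverse mod $p$.

We approximate a controlled $p$-adic Lagrangian by an integral one. The long matrix entries are then highly divisible by $p$, and we replace each by a chain of short entries. Simple connectivity of $M$ lets us do this while keeping the form zero.

*Proof.* Choose a controlled Lagrangian inclusion $\hat\jmath:L_0\otimes\mathbb Z_p\to K\otimes\mathbb Z_p$ with a controlled left inverse. Move all positions to vertices of triangulations with mesh tending to zero. Let $\rho=\rho_i\to0$ bound the mesh and the propagations of $\psi$ and $\hat\jmath$. We work at one level, and produce $j$ with propagation at most $10\rho$.

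**Step 1: paths.** A *path* is a finite sequence of vertices in which consecutive vertices are equal or adjacent. Its length $|\gamma|$ is its number of steps. An *elementary move* repeats a vertex, or inserts $w$ between consecutive vertices $u,v$ when $\{u,w,v\}$ spans a simplex, or undoes one of these operations.

For all vertices $u,v$, choose a path $\omega(u,v)$ that stays within $\rho$ of a shortest curve. Arrange that $\omega(v,u)$ is its reverse and that $|\omega(u,u)|=0$. Let $T_0$ bound the lengths of these paths.

Since $M$ is simply connected, there is $T\ge3T_0$ with the following property. Any two paths of length at most $3T_0$ with the same endpoints are related by elementary moves through paths of length at most $T$. Put $m=T+2T_0+1$.

**Step 2: approximation.** Identify $K$ with the standard hyperbolic form of rank $2s$ over $\mathbb Z$. Every Lagrangian over $\mathbb F_p$, and hence over $\mathbb Z_p$, is complementary to one of the $2^s$ coordinate Lagrangians. After interchanging some coordinates, the image of $\hat\jmath$ is therefore the graph of a matrix $\chi-\epsilon\chi^*$. The map $\hat\jmath$ is the graph inclusion composed with an element of $GL_s(\mathbb Z_p)$.

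Multiply one column of $\hat\jmath$ by a unit, so that this element lies in $SL_s(\mathbb Z_p)$. Approximate it by an element of $SL_s(\mathbb Z)$, and approximate $\chi$ by an integer matrix. We obtain an integral Lagrangian inclusion $j_0\equiv\hat\jmath \pmod{p^m}$. Thus
$$j_0=a+p^me,$$
where $a,e$ are integer matrices and $a$ has propagation at most $\rho$.

**Step 3: new variables.** Let $L$ have one basis element for each pair $(x,\gamma)$, where $x$ is a basis element of $L_0$ and $\gamma$ is a path of length at most $T$ starting at the position of $x$. Place this element at the endpoint of $\gamma$. Denote the corresponding coordinate function by $x_\gamma\in L^*$, and write $x$ for it when $|\gamma|=0$.

Then $L=L_0\oplus P$, where $P$ is spanned by the pairs with $|\gamma|>0$. Let $\gamma^-$ be $\gamma$ without its last step. Define $\ell:L\to P$ by its coordinates
$$\ell_{x,\gamma}=x_\gamma-p\,x_{\gamma^-}.$$
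The restriction $\ell|_P$ is unitriangular, hence invertible. The kernel of $\ell$ is the image of the map $\iota:L_0\to L$ given by $\iota^*x_\gamma=p^{|\gamma|}x$. So $L=\iota L_0\oplus P$.

We write $\omega(x,y)$ for the chosen path between the positions of two basis elements. Define $A:L\to K$ by its coordinates, one for each basis element $z$ of $K$:
$$A_z=\sum_x\Bigl(a_{zx}\,x+p^{\,m-|\omega(x,z)|}\,e_{zx}\,x_{\omega(x,z)}\Bigr).$$
Both $A$ and $\ell$ have propagation at most $\rho$, and $A\iota=j_0$. Hence $(A,\ell):L\to K\oplus P$ is split injective. Modulo $p$ it equals $a\oplus1_P$, which has a controlled left inverse.

It remains to add a $P^*$-component on which the form cancels. Put
$$q=A^*\psi A\in L^*\otimes L^*.$$
Let $J\subset L^*\otimes L^*$ be the subgroup generated by:

* all tensors $\chi-\epsilon\chi^*$;
* all tensors $y_\delta\otimes\ell_{x,\gamma}$ for which the endpoints of $\gamma$ and $\delta$ are within $10\rho$.

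Then $J$ also contains the corresponding tensors $\ell_{x,\gamma}\otimes y_\delta$.

Suppose that $q\in J$. Then there is a map $w:L\to P^*$, of propagation at most $10\rho$, such that $q+\sum w_{x,\gamma}\otimes\ell_{x,\gamma}$ has the form $\chi-\epsilon\chi^*$. This says that the form on $K\oplus H(P)$ vanishes on $j=(A,\ell,w)$. Since $j$ is split injective of half rank, it satisfies (1). It satisfies (2) because $(A,\ell)$ does.

**Step 4: proof that $q\in J$.** In this step $\equiv$ means congruence modulo $J$. For a path $\omega$ from $x$ to $y$ of length at most $T$, put $[\omega]_{xy}=x_\omega\otimes y$. We use two rules.

*(i) If $\gamma,\delta$ have the same endpoint and $|\gamma|+|\delta|\le T$, then $x_\gamma\otimes y_\delta\equiv[\gamma\delta^{-1}]_{xy}$.*

Indeed, if $v$ is the endpoint of $\delta^-$, then
$$x_\gamma\otimes y_\delta\equiv p\,x_\gamma\otimes y_{\delta^-}\equiv x_{\gamma v}\otimes y_{\delta^-}.$$
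Now induct on $|\delta|$.

*(ii) The class of $p^{T-|\omega|}[\omega]_{xy}$ is unchanged by elementary moves among paths of length at most $T$.*

Suppose $\omega'$ is obtained by inserting a vertex $v'$ in a step $u,v$ of $\omega$. Let $\alpha$ be the part of $\omega$ from $x$ to $u$, and $\beta$ the reversed part from $y$ to $v$. By (i),
$$[\omega]_{xy}\equiv x_{\alpha v}\otimes y_\beta\equiv p\,x_\alpha\otimes y_\beta,\qquad
[\omega']_{xy}\equiv x_{\alpha v'}\otimes y_{\beta v'}\equiv p^2x_\alpha\otimes y_\beta .$$
Repeating a vertex multiplies the class by $p$ in the same way. This proves (ii).

Now expand $q$. It is the sum of $a^*\psi a$, in the variables $x$, and of monomials with coefficients divisible by $p^{m-T_0}$. Since $j_0$ is a Lagrangian, $a^*\psi a$ agrees modulo $p^m$ with some $\chi-\epsilon\chi^*$. This remains true after deleting the entries of $\chi$ at distance greater than $3\rho$. Subtract this truncated tensor from $q$. We find that $q$ is congruent to a sum of multiples of monomials $x_\gamma\otimes y_\delta$ such that:

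* $|\gamma|,|\delta|\le T_0$;
* the endpoints of $\gamma$ and $\delta$ are within $3\rho$;
* the coefficient is divisible by $p^{m-T_0}$.

For such a monomial, let $\beta$ be the chosen path from the endpoint of $\gamma$ to that of $\delta$. It stays within $4\rho$ of the latter point. Hence
$$p^{|\beta|}x_\gamma\otimes y_\delta\equiv x_{\gamma\beta}\otimes y_\delta\equiv[\gamma\beta\delta^{-1}]_{xy}.$$
The remaining coefficient is divisible by $p^T$, and the path has length at most $3T_0$. By (ii) and the choice of $T$,
$$q\equiv\sum_{x,y}t_{xy}\,[\omega(x,y)]_{xy}$$
for some integers $t_{xy}$.

Pull back along $\iota$. Both $\iota^*q=j_0^*\psi j_0$ and the elements of $\iota^*J$ have the form $\chi-\epsilon\chi^*$. So the matrix $(p^{|\omega(x,y)|}t_{xy})$ has this form too. It follows that $t_{xy}+\epsilon t_{yx}=0$ and $t_{xx}\in(1-\epsilon)\mathbb Z$.

Rule (i) gives $[\omega(y,x)]_{yx}\equiv\epsilon[\omega(x,y)]_{xy}$, so the off-diagonal terms cancel in pairs. The diagonal terms are multiples of $(1-\epsilon)\,x\otimes x\in J$. Thus $q\in J$. ∎

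## 4. Proof of Theorem C

Start with $g:N_1\to M$ as in (S2).

### Even dimensions

Here $d=2n\ge6$, and $C(g)\simeq K[n]$ carries a controlled $(-1)^n$-quadratic form. At each level this is Wall's intersection and self-intersection form. It is hyperbolic at each level, because its signature or Arf invariant is the surgery obstruction of $f$. By (S1) and (S3), after small connected sums it is also hyperbolic in $\mathcal A(\mathbb Z_p)$.

Apply Proposition 3.1, and realize $K'=K\oplus H(P)$ by further connected sums. Represent the images under $j$ of the basis of $L$ by small framed immersed spheres. Their intersection and self-intersection numbers vanish. Every Whitney circle lies in at most two intersecting small spheres, so it bounds a small disc. As $n\ge3$, these discs can be made disjoint and embedded, with interiors missing the spheres. Simultaneous Whitney moves give disjoint small framed embeddings.

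Surgery on these spheres gives $g':N'\to M$ with kernel complex
$$L\xrightarrow{\ j\ }K'\xrightarrow{\ j^*\lambda\ }L^*,$$
where $\lambda$ is the intersection form. This complex is exact at each level. Also $N'$ is simply connected. So $g'$ is a homotopy equivalence normally bordant to $f$. Since $L_{d+1}(\mathbb Z)=0$, the surgery exact sequence identifies $N'$ with $N$ so that $g'\simeq f$.

Modulo $p$, let $r$ be a controlled left inverse of $j$, and put $s=\lambda^{-1}r^*$. Then $j^*\lambda s=1$. By levelwise exactness, the maps $s$ and $r(1-sj^*\lambda)$ form a contraction. They are controlled, so $g'$ is a controlled $\mathbb F_p$-equivalence.

### Odd dimensions

Here $d=2n+1\ge5$. Write $C(g)\simeq(C_{n+1}\xrightarrow{\partial}C_n)$ and put $\epsilon=(-1)^{n+1}$.

We recall the algebraic surgery formula [R1, I, §4], suppressing universal signs. Data with target $P^*[n+1]$ consist of arbitrary maps $j:C_{n+1}\to P^*$ and $\theta:P\to P^*$. The effect is the two-term complex
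$$\begin{pmatrix}\partial&u\\ j&\theta+\epsilon\theta^*\end{pmatrix}:\ C_{n+1}\oplus P\longrightarrow C_n\oplus P^*,\tag{4.1}$$
where $u:P[n]\to C$ is Poincaré dual to $j$. The trace has underlying complex the cone of $u$.

By (S1) and (S3), there are such data over $\mathbb F_p$ with contractible effect. Lift their map $u$ to a controlled integral map. Represent it by a link of small framed embedded $n$-spheres in $N_1$, using general position. Let $W$ be the trace of surgery on this link, with other end $N_2$.

By (S1), $W$ gives controlled integral surgery data $(j,\theta)$. Modulo $p$, the map $j$ is controlled homotopic to the map in the chosen data, because their Poincaré duals are homotopic. Transport the chosen data along this homotopy. We obtain a controlled integer matrix $\chi$ such that $(j,\theta+\chi)$ has contractible effect mod $p$.

Work mod $p$. Then $(\partial,u)$ is split surjective with control. Its kernel $G$ is, at each level, the kernel homology of $W$ in degree $n+1$. Consider the maps
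$$a:G\to H_{n+1}(W,N_1)=P,\qquad b:G\to H_{n+1}(W,N_2)=P^*.$$
In (4.1), $a$ is the projection and $b$ is the restriction of the second row. So
$$b+(\chi+\epsilon\chi^*)a:G\to P^*\tag{4.2}$$
is a controlled isomorphism.

Change the link by a small regular homotopy whose track has intersection matrix $\chi+\epsilon\chi^*$. This uses finger moves along small arcs, as in [W1, Theorem 5.8]. The tracks identify the new trace with $W$ by a controlled homotopy equivalence rel $N_1$. Thus $G$ and $a$ are unchanged.

The map $b$ is intersection with the framed cores of the handles. A cycle $z$ runs over these cores with multiplicities $a(z)$, and the tracks add their intersection matrix to that of the cores. So $b$ is replaced by (4.2). The new surgery therefore produces a controlled $\mathbb F_p$-equivalence $g':N'\to M$.

It remains to identify $N'$. We do this at each level, without control. The manifold $N'$ is simply connected and $g'$ is $n$-connected. Choose a normal bordism $\Phi:V\to M$ from $f$ to $g'$, and make $\Phi$ $(n+1)$-connected by interior surgery.

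Both $H_*(V,N)$ and $H_*(V,N')$ vanish in degrees at most $n$. By duality, $H_*(V,N)$ is free and concentrated in degree $n+1$. By Smale's minimal handle theorem, $V$ is obtained from $N\times I$ by attaching only $(n+1)$-handles. The attaching spheres are null-homotopic in $V$, hence in $M$, hence in $N$.

Zeeman's engulfing theorem [Z, Chapter 7] states that a null-homotopic compact $n$-dimensional subpolyhedron of a closed 1-connected $d$-manifold lies in a ball if $n\le d-3$ and $2n\le d-1$. So the attaching link lies in a ball. Consequently
$$V=(N\times I)\,\natural\,V_0,\qquad N'=N\#\Sigma,\qquad \Sigma=\partial V_0,$$
where $V_0$ is homotopy equivalent to a wedge of $(n+1)$-spheres. The manifold $\Sigma$ is simply connected. It is an $\mathbb F_p$-homology sphere, because $N'$ and $N$ have the same mod $p$ Betti numbers.

The collapse $c:N'\to N$ extends to a retraction $\bar c:V\to N$. The maps $\Phi$ and $f\bar c$ agree on $N$. With coefficients in $\mathbb Z/p^r$, the difference $\Phi^*-(f\bar c)^*$ therefore takes values in the image of $H^{n+1}(V_0)$. Its restriction to $N'$ factors through $H^{n+1}(\Sigma;\mathbb Z/p^r)=0$. Thus $g'^*=c^*f^*$. ∎

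## 5. The $p$-complete configuration spaces

In this section cohomology has coefficients in $\mathbb F_p$ unless stated otherwise. Relative cohomology of a map means that of its mapping cylinder. We also write $g_i$ for the powers $g_i^S$. The notation $O'\Subset O$ means that the closure of $O'$ is a compact subset of $O$.

Call a sequence $g_i:N_i\to M$ *locally acyclic* if, for every finite $S$ and all open $O'\Subset O\subset M^S$, the restriction
$$H^*(O,g_i^{-1}O)\to H^*(O',g_i^{-1}O')$$
is zero for all large $i$.

**Lemma 5.1.** Both sequences $g_i$ and $c_i$ in Theorem C are locally acyclic.

*Proof.* Tensor powers of controlled chain equivalences are controlled chain equivalences. So the cone of $g_i^S$ has a controlled contraction mod $p$. For large $i$ there are subcomplexes $O'\subset B'\subset B\subset O$ such that the contraction carries chains over $B'$ to chains over $B$. The inclusion then induces zero on relative homology, and hence on relative cohomology.

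The point inverses of $c_i^S$ are products of points and punctured $\mathbb F_p$-homology spheres. They are acyclic, so the relative groups vanish by the Vietoris–Begle theorem. ∎

We use the $\infty$-category of $p$-profinite spaces [L1, §§2.6, 3]. It has the following properties.

* It has all small limits and colimits, and the completion functor $X\mapsto X^\vee$ preserves colimits.
* Cochains take colimits to limits, and cofiltered limits to colimits.
* A map is an equivalence if and only if it is an isomorphism on $\mathbb F_p$-cohomology.
* For $X$ simply connected of finite type, the right adjoint of completion takes $X^\vee$ to the usual $p$-completion $X^\wedge_p$.

Fix a nonprincipal ultrafilter $\mathcal U$ on the set of levels. For a sequence of spaces, put
$$\langle X_i\rangle=\lim_{J\in\mathcal U}\Bigl(\coprod_{i\in J}X_i\Bigr)^\vee .$$
Its cohomology with coefficients in $\mathbb Z/p^r$ is the ultraproduct of the groups $H^*(X_i;\mathbb Z/p^r)$. In particular, the fold map $\langle X\rangle\to X^\vee$ is an equivalence for a constant sequence of finite type.

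For a non-discrete partition $\pi$ of $S$, let $\Delta_\pi(M)\subset M^S$ be the corresponding diagonal. For a set $D$ of such partitions, put
$$U_D(M)=M^S\setminus\bigcup_{\pi\in D}\Delta_\pi(M).$$
These spaces include $M^S$ and $F_S(M)$. They are simply connected and have the homotopy types of finite complexes.

**Proposition 5.2.** Let $g_i:N_i\to M$ be a locally acyclic sequence of maps of closed connected oriented $d$-manifolds. There are equivalences
$$\vartheta_D:U_D(M)^\vee\to\langle U_D(N_i)\rangle,$$
natural for inclusions, permutations and coordinate projections. For $D=\emptyset$, this is the inverse of the map induced by the $g_i$.

*Proof.* For an open set $O\subset M^S$, define
$$E_g(O)=\operatorname*{colim}_{O'\Subset O}\langle g_i^{-1}O'\rangle .$$
There are natural maps
$$O^\vee\longleftarrow E_{\rm id}(O)\longleftarrow E_g(O)\longrightarrow\langle g_i^{-1}O\rangle .$$
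The first is an equivalence, because $O$ has an exhaustion by relatively compact open sets of finite type. Along this exhaustion, the relative cohomology groups for the second map form a tower with zero transition maps, by local acyclicity. The Milnor sequence shows that the second map is an equivalence too.

Points with distinct images are distinct, so $g_i^{-1}U_D(M)\subset U_D(N_i)$. Taking $O=U_D(M)$ defines $\vartheta_D$, with the stated naturality.

We prove that $\vartheta_D$ is an equivalence by induction on $|D|$. Taking $O'=O=M^S$ shows that $g_i$ is a mod $p$ homology equivalence for large $i$. This handles $D=\emptyset$.

Let $D=\{\pi\}$. Duality identifies the map $H^*(M^S,U_D(M))\to H^*(M^S)$ with
$$H_*(\Delta_\pi(M))\to H_*(M^S).$$
This is injective, because the diagonal is a retract. The same holds for $N_i$. Under Poincaré duality, $g_i^*$ is a unit multiple of $(g_i)_*^{-1}$. Moreover $(g_i)_*$ carries $H_*(\Delta_\pi(N_i))$ isomorphically onto $H_*(\Delta_\pi(M))$. Hence $\vartheta_\emptyset^*$ matches the images of the two relative cohomology groups. So $\vartheta$ is an isomorphism on these relative groups, and $\vartheta_D$ is an equivalence by the five lemma.

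For the inductive step, note that
$$U_{D\cup\{\pi\}}=U_D\cap U_{\{\pi\}},\qquad U_D\cup U_{\{\pi\}}=U_{D'},$$
where $D'$ consists of the joins of $\pi$ with the members of $D$. Since $|D'|\le|D|$, the Mayer–Vietoris sequences finish the proof. ∎

Apply Proposition 5.2 to $g_i$ and to $c_i$. We get
$$U_D(N)^\vee\simeq\langle U_D(N\#\Sigma_i)\rangle\simeq U_D(M)^\vee ,$$
and hence natural equivalences
$$\varphi_p:U_D(N)^\wedge_p\xrightarrow{\ \simeq\ }U_D(M)^\wedge_p.\tag{5.1}$$
This proves **Theorem A(3)**.

Since $g_i^*=c_i^*f^*$ modulo every $p^r$, the map $\varphi_p$ induces $f^*$ on $H^*(M;\mathbb Z_p)$. By naturality for projections, it induces $(f^S)^*$ on $H^*(M^S;\mathbb Q_p)$.

## 6. Assembling the primes

For Theorem A(1), let $\Lambda=\mathbb Z[\frac12]$ and let $p$ range over the odd primes. For Theorem A(2), let $\Lambda=\mathbb Z$ and let $p$ range over all primes. The ring $\hat\Lambda=\prod_p\mathbb Z_p$ is faithfully flat over $\Lambda$. For a finitely generated $\Lambda$-module $B$, write $\hat B=B\otimes\hat\Lambda$.

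Let $I$ be a finite skeleton of the category indexing $F_{\le k}$. Let $X$ and $Y$ be the $\Lambda$-localizations of $F_{\le k}(N)$ and $F_{\le k}(M)$. Equivalences at every prime do not in general give an equivalence $X\simeq Y$. Here they do, because they are compatible in the following sense.

**Lemma 6.1.** For each $q$, the functors $\pi_qX$ and $\pi_qY$ on $I$ have finite filtrations by $\Lambda$-module subfunctors, together with isomorphisms of the graded quotients, such that every $\varphi_p$ respects the completed filtrations and induces the completions of these isomorphisms.

*Proof.* Consider triples consisting of finite-dimensional rational vector spaces $V,V'$ and isomorphisms $V\otimes\mathbb Q_p\to V'\otimes\mathbb Q_p$, one for each $p$. A morphism of triples is a compatible pair of rational linear maps. Triples form an abelian category.

Call a triple *constant* if all its isomorphisms come from one rational isomorphism. Subobjects and quotients of constant triples are constant. Call a triple *unipotent* if it is an iterated extension of constant triples. Unipotent triples are closed under subquotients, extensions, tensor products and duals.

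The equivalences (5.1) make the rational cohomology and homotopy groups of the spaces $U_D$ into triples. We check unipotence in stages.

* The triple $H^*(M^S)$ is constant.
* Its subobject $H^*(M^S,U_{\{\pi\}})$ is therefore constant.
* By the Mayer–Vietoris induction of §5, every $H^*(U_D)$ is unipotent.
* By induction on degree in the Serre spectral sequence of the path fibration, $H^*(\Omega F_S)$ is unipotent.
* The rational Hurewicz map $\pi_q(F_S)\otimes\mathbb Q\to H_{q-1}(\Omega F_S;\mathbb Q)$ is injective. So $\pi_q(F_S)\otimes\mathbb Q$ is unipotent.

Every triple has a largest constant subobject, and morphisms preserve it. Iterating gives a functorial filtration of each unipotent triple, with constant quotients. Filter $\pi_qX$ and $\pi_qY$ by their torsion subgroups, followed by the preimages of this filtration.

On the finite torsion subgroups, the $\varphi_p$ together define an isomorphism. The other graded quotients are torsion free. On each of them the $\varphi_p$ come from one rational isomorphism. That isomorphism matches the lattices over every $\mathbb Z_p$, so it matches them over $\Lambda$. ∎

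Refine the Postnikov towers of $X$ and $Y$ using these filtrations. Both become towers of diagrams $\cdots\to Z_1\to Z_0=*$, in which $Z_j$ is the fibre of a map
$$Z_{j-1}\to K(A_j,n_j+1).$$
Here we use the classification of fibrations with Eilenberg–Mac Lane fibres in diagram categories [L2, §7.2.2]. The integers $n_j\ge2$, and the functors $A_j$ from $I$ to finitely generated $\Lambda$-modules, are the same for $X$ and $Y$.

Let $\mathcal B_j$ be the space of such towers of length $j$. Thus $\mathcal B_0=*$, and the fibre of $\mathcal B_j\to\mathcal B_{j-1}$ over $Z$ is $\operatorname{Map}_I(Z_{j-1},K(A_j,n_j+1))$. Let $\hat{\mathcal B}_j$ be the product over $p$ of the analogous spaces with coefficients $A_t\otimes\mathbb Z_p$. Completion gives a map $\mathcal B_j\to\hat{\mathcal B}_j$. By Lemma 6.1, the towers of $X$ and $Y$ have the same image in $\pi_0\hat{\mathcal B}_j$.

**Lemma 6.2.** The map $\pi_0\mathcal B_j\to\pi_0\hat{\mathcal B}_j$ is injective.

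*Proof.* Call a group homomorphism $\Gamma\to\hat\Gamma$ a *completion* if the two groups have compatible finite subnormal series on whose quotients the map has the form $B\to\hat B$. Completions are closed under extensions. We use the following observation.

(†) *Let $\Gamma\to\hat\Gamma$ be a completion, and let $\delta:\Gamma\to B$ and $\hat\delta:\hat\Gamma\to\hat B$ be compatible homomorphisms. Then $\operatorname{im}\delta$ is a submodule with completion $\operatorname{im}\hat\delta$, and $\ker\delta\to\ker\hat\delta$ is a completion.*

For a series of length one, $\hat\delta$ is automatically continuous. It is therefore the completion of $\delta$, and (†) follows from flatness. In general, apply induction to the next term $\Gamma'$ of the series, and then apply the length one case to $\Gamma/\Gamma'\to B/\delta\Gamma'$.

We prove by induction on $j$ that $\mathcal B_j\to\hat{\mathcal B}_j$ is injective on $\pi_0$ and is a completion on every $\pi_q$, $q\ge1$, at every base point. Fix $Z\in\mathcal B_{j-1}$, and let $\Gamma\to\hat\Gamma$ be the map on fundamental groups there.

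The homotopy groups of the fibre over $Z$ are the diagram cohomology groups $H^*_I(Z_{j-1};A_j)$. They are computed by a first quadrant spectral sequence with
$$E_1^{s,t}=\prod_{i_0\to\dots\to i_s}H^t(Z_{j-1}(i_0);A_j(i_s)).$$
These products are finite. So the homotopy groups of the fibre are finitely generated $\Lambda$-modules, and those of the completed fibre are their completions.

Let $H$ be $\pi_0$ of the fibre. We claim that it has a finite filtration by submodules $H=H_0\supset H_1\supset\cdots$, ending in zero, such that $\hat\Gamma$ preserves each $\hat H_t$ and acts trivially on the quotients. The existence of such a filtration passes to extensions, and to subquotients with invariant completions. The group $\hat\Gamma$ acts trivially on the cohomology of the Eilenberg–Mac Lane fibres of the completed tower. The claim therefore follows from the Serre spectral sequences of the tower and the spectral sequence above.

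Fix $h\in H$. Let $\Gamma_t$ and $\hat\Gamma_t$ be the stabilizers of $h$ modulo $H_t$ and $\hat H_t$. Then
$$\delta_t:\Gamma_t\to H_t/H_{t+1},\qquad\gamma\mapsto\gamma h-h,$$
is a homomorphism with kernel $\Gamma_{t+1}$, and similarly with hats. By (†), every $\Gamma_t\to\hat\Gamma_t$ is a completion. In particular, this holds for the stabilizers of $h$ itself.

Suppose $h'\in H$ lies in the $\hat\Gamma$-orbit of $h$, and $h'\equiv h$ modulo $H_t$. Then the class of $h'-h$ lies in $\operatorname{im}\hat\delta_t$. By (†) and faithful flatness, it lies in $\operatorname{im}\delta_t$. Acting on $h'$ by an element of $\Gamma_t$, we can therefore arrange $h'\equiv h$ modulo $H_{t+1}$. By induction, $h'$ lies in the $\Gamma$-orbit of $h$. The components of $\mathcal B_j$ over the component of $Z$ are exactly the $\Gamma$-orbits in $H$. This proves injectivity on $\pi_0$.

Finally, consider the long exact sequence of $\mathcal B_j\to\mathcal B_{j-1}$. It expresses $\pi_q\mathcal B_j$ as an extension of a kernel by a cokernel, with the stabilizer of $h$ in place of the kernel when $q=1$. The maps on these pieces are completions, by (†) and the statement about stabilizers. This completes the induction. ∎

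**Proof of Theorem A(1) and (2).** By Lemma 6.2, the Postnikov truncations $P_mX$ and $P_mY$ are equivalent diagrams for every $m$. Choose $m>kd+k$. We lift the resulting map $F_{\le k}(N)\to P_mY$ to $Y$, by induction on the cardinality $r\le k$.

At stage $r$ this is an equivariant lifting problem for the symmetric group on $r$ letters. The map to be lifted through is the relative matching map of $Y\to P_mY$. Its fibres are at least $(m-r)$-connected, being total fibres of $r$-cubes of $m$-connected spaces. The symmetric group acts freely on the $r$-point configuration space of $N$, which has dimension $rd$. So there are no obstructions.

The resulting map $X\to Y$ is objectwise an isomorphism on $\Lambda$-homology through degree $m$. Both sides have no homology above degree $kd$. They are simply connected and $\Lambda$-local, so the map is an equivalence. ∎

**Proof of Corollary B.** Let $f:N\to M$ and $f':N'\to M$ be homotopy equivalences with $\kappa(f)=\kappa(f')$, and put $h=f^{-1}f'$. The composition formula $t(f')=t(f)+f_*t(h)$ of [R4] gives $\kappa(h)=0$. Parts (1) and (2) now follow from Lemma 2.1 and Theorem A(2).

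For (3), oriented rank 6 vector bundles over $S^4$ are classified by $\pi_3SO(6)=\mathbb Z$ and are distinguished by $p_1$. The corresponding spherical fibrations are classified by a finite group. So infinitely many of the sphere bundles are fibre homotopy trivial. Their total spaces are homotopy equivalent to $S^4\times S^5$, for which $b=0$. The first Pontryagin class of each total space is the pullback of that of the bundle, so its divisibility in $H^4\cong\mathbb Z$ takes infinitely many values. ∎
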